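\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\C}{{\bf C}}
\newcommand{\E}{{\bf e}}
\newcommand{\Esh}{{\bf e}_{\rm sh}}
\newcommand{\chz}{c_{HZ}}
\newcommand{\cho}{c^{\circ}_{HZ}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Int}{{\rm Int}\,}
\newcommand{\supp}{{\rm supp}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Sharp Bounds for Symplectic Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Hofer discovered that the energy needed to move a subset of Euclidean space off itself is at least the capacity of the subset. Lalonde and McDuff explained this geometrically. They measured energy by the thickness of a hypersurface in $M\times\R^2$ whose characteristics carry the set to its new position, and they used the hypersurface to wrap a ball into a cylinder $M\times B^2$. In general the wrapping loses a factor of $2$. For Hofer's own energy this factor was later removed by Floer theory, on closed manifolds by Usher and on convex ones by Sugimoto. Usher raised the problem of reaching all tame manifolds, and expected that it would need other methods.

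We prove the sharp inequality on every tame symplectic manifold, with no semi-positivity assumption. It holds for the hypersurface energy, and even for a smaller quantity: the area of the shadow cast on $\R^2$ by those characteristics which start in the given set. The capacity may be taken to be the $\pi_1$-sensitive Hofer--Zehnder capacity, which dominates Gromov's. The idea is to place in the cylinder a domain which is not a ball, and to measure this domain by a Hamiltonian with no fast periodic orbits.

The second half of the paper establishes the non-squeezing theorem for such Hamiltonians. No Floer theory is used. We choose an almost complex structure for which every holomorphic sphere has area essentially at least the variation of the Hamiltonian along it, so that a single sphere gives the estimate. We then deduce that on an arbitrary symplectic manifold the sharp inequality survives up to a threshold, which depends only on a compact set containing the motion.

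\section{The Main Results}

Let $(M,\om)$ be a connected symplectic manifold of dimension $2n$ without boundary, and give $M\times\R^2$ the form $\om+dt\wedge dz$. A {\bf disjunction} of an open set $U\subset M$ is an embedding
$$
\Phi:U\times[0,1]\to M\times[0,1]\times\R
$$
with the following properties.
\begin{itemize}
\item It pulls $\om+dt\wedge dz$ back to $\om$. Thus the lines $\{x\}\times[0,1]$ go to characteristics of the image.
\item $\Phi(x,s)=(x,s,0)$ near $U\times\{0\}$, and $\Phi(x,s)=(\phi(x),s,0)$ near $U\times\{1\}$, for some map $\phi:U\to M$.
\item $\phi(U)\cap U=\emptyset$.
\end{itemize}
The {\bf monodromy} $\phi$ is then a symplectic embedding homotopic to the inclusion. It need not extend to $M$. The {\bf shadow} of $\Phi$ is the projection of its image to the $(t,z)$-plane. For $A\subset M$, let $\Esh(A)$ be the infimum of the areas (Lebesgue measures) of the shadows of all disjunctions of $\Int A$. It is infinite if there are none.

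Lalonde and McDuff \cite{LM}, following Eliashberg and Hofer \cite{EH}, work with copies of $M\times[0,1]$ in $M\times[0,1]\times\R$ which are flat near the ends and at infinity. Their semi-norm $\|\phi\|$ on the Hamiltonian group is the infimum of the lengths of intervals $I$ such that $M\times[0,1]\times I$ contains such a hypersurface with monodromy $\phi$. Their disjunction energy $\E(A)$ is the infimum of $\|\phi\|$ over all $\phi$ with $\phi(A)\cap A=\emptyset$. Let $\E_H(A)$ be defined in the same way from Hofer's norm. Keeping only the characteristics that start in $\Int A$, and recalling that the graph of a Hamiltonian is one of these hypersurfaces, we see that
$$
\Esh(A)\le\E(A)\le\E_H(A).
$$
The same graph shows that $\Esh\le\E_H$ also when Hofer's norm is defined by $\int_0^1(\max H_t-\min H_t)\,dt$.

Call a smooth function on $M$ {\bf slow} if its Hamiltonian flow has no non-constant closed orbit of period $<1$ which is contractible in $M$. Put
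$$
\cho(A)=\sup\{\max F:\ F\ge0 \mbox{ is slow, with compact support in }\Int A\}.
$$
Forbidding all non-constant closed orbits of period $<1$ gives $\chz(A)$. The usual definitions impose further conditions on $F$, which cannot increase the supremum. Let $B^{2n}(u)$ be the standard ball of capacity $u=\pi\,({\rm radius})^2$, and let $c(A)$ be the supremum of those $u$ for which it embeds symplectically in $\Int A$. Then
$$
c(A)\le\chz(A)\le\cho(A).
$$

Finally, $M$ is {\bf tame}, or geometrically bounded, if it has a compatible almost complex structure $J_M$ whose metric is uniformly equivalent to a complete metric with sectional curvature bounded above and positive injectivity radius. Closed manifolds, completed convex manifolds and twisted cotangent bundles of closed manifolds are tame. So are products and coverings of tame manifolds.

\begin{theorem}\label{main}
If $(M,\om)$ is tame, then every $A\subset M$ satisfies
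$$
\Esh(A)\ge\cho(A).
$$
In particular, $\E(A)\ge c(A)$.
\end{theorem}

\begin{cor}\label{dyn}
Let $M$ be tame and $A\subset M$ compact.

{\rm(i)} $\cho(A)\le\E(A\times S^1)$, where the energy is taken in $M\times T^*S^1$.

{\rm(ii)} Let $F\ge0$ be any smooth function with support in $\Int A$. For a regular value $h>0$, let $T(h)\in(0,\infty]$ be the infimum of the periods of the contractible closed orbits on $F^{-1}(h)$. Then
$$
\int_0^{\max F}T(h)\,dh\le\Esh(A).
$$
\end{cor}

Without any assumption at infinity we have the following.

\begin{theorem}\label{any}
Let $K$ be a compact subset of an arbitrary symplectic manifold $M$. There is $r(K)>0$ such that, if a disjunction of an open set $U$ has its image in $K\times\R^2$, then its shadow has area at least
$$
\min\{\chz(U),\,r(K)\}.
$$
\end{theorem}

A map other than the identity disjoins some ball. Hence $\|\cdot\|$ is non-degenerate on tame manifolds and on relatively compact open subsets of arbitrary symplectic manifolds. The second case includes interiors of compact symplectic manifolds with boundary.

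\begin{remark}
{\bf(i)} The constant in Theorem~\ref{main} is optimal on every $M$. A standard ball in a sufficiently large Darboux chart is displaced with Hofer energy arbitrarily close to its capacity.

\smallskip\noindent
{\bf(ii)} Theorem 1.1 of \cite{LM} gives $\E(A)\ge\frac12c(A)$, and gives the constant $1$ for the larger ``proper'' disjunction energy. On tame manifolds Theorem~\ref{main} contains both parts. It also contains their local versions for pieces of hypersurface with flat ends.

The inequality $\cho\le\E_H$ is due to Hofer \cite{H} for $\R^{2n}$, to Frauenfelder, Ginzburg and Schlenk \cite{FGS} for aspherical convex manifolds, to Usher \cite{U} for closed manifolds, and to Sugimoto \cite{Su} for all convex manifolds. For tame manifolds satisfying a semi-positivity condition, Schlenk \cite{Sch} proved Corollary~\ref{dyn}(i) with $4\,\E_H$ on the right. Theorem~\ref{main} settles the tame case of the question in \cite[\S1]{U}. Results about $\E_H$ do not bound $\E$ or $\Esh$ from below, and for these the theorem appears to be new even when $M$ is closed. The use of shadows is borrowed from the work of Cornea and Shelukhin \cite{CS} on Lagrangian cobordisms.

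\smallskip\noindent
{\bf(iii)} Some hypothesis at infinity is needed in Theorem~\ref{main}. This is a direct consequence of work of Murphy \cite{Mu}. She shows that a contact structure in dimension $\ge5$ can be changed inside any Darboux chart so that, in the new symplectization, every closed Lagrangian submanifold is smoothly isotopic to an exact one. Do this to the unit cotangent bundle of $T^4$, in a chart missing a torus $\{p=p_0\}$. The result is a $\pi_1$-injective exact Lagrangian torus. The Liouville flow moves it off itself through exact Lagrangians, so a small Weinstein neighborhood has finite $\E_H$. But every function of the momenta in that neighborhood is slow, and so $\cho=\infty$.

\smallskip\noindent
{\bf(iv)} The inequalities of \cite{LM} are stated for all symplectic manifolds. We do not recover that generality: without tameness we prove only Theorem~\ref{any}, and make no claim beyond the threshold $r(K)$. Nor do we use the theorems of \cite{LM}. We were unable to justify the last isotopy in the proof of Lemma 4.7 of the preprint version, which has to exchange the roles of the two factors of a bidisc without raising the energy. Compare the non-isotopic embeddings of bidiscs in \cite{FHW}.
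\end{remark}

Theorem~\ref{main} will be derived from a statement about cylinders.

\begin{theorem}[Non-Squeezing Theorem for slow functions]\label{squ}
Let $M$ be tame and let $\sigma$ be an area form on $S^2$ of total area $\lambda$. Let $H$ be a slow function on $(M\times S^2,\om\oplus\sigma)$ which vanishes on some fiber $M\times\{y_0\}$. Suppose that there is a compact set $K\subset M$ such that, outside $K\times S^2$, $H$ is the pull-back of a function on $S^2$. Then $\max H\le\lambda$. In particular,
$$
\cho\big(M\times B^2(\lambda)\big)\le\lambda .
$$
\end{theorem}

\begin{remark}
For closed $M$, bounds of this kind go back to Floer, Hofer and Viterbo \cite{FHV,HV}, and were extended by Liu and Tian \cite{LT} and by McDuff and Slimowitz \cite{MSl}. Those proofs rely on the circle symmetry of a perturbed Cauchy--Riemann equation. We instead stretch the almost complex structure across the levels of $H$. This idea is due to Fish and Hofer \cite{FH}, who used it to prove almost existence of periodic orbits by means of feral curves. Here an elementary estimate takes the place of their compactness theory and yields the exact constant. Our only deep input is the existence of the genus $0$ Gromov--Witten invariants of tame manifolds, which we quote in \S3.
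\end{remark}

Hamiltonian vector fields are defined by $\iota_{X_H}\om=-dH$. For $\eps>0$, we fix a smooth function $f_\eps:\R\to[0,\infty)$ which vanishes on $(-\infty,\eps/2]$ and satisfies $0\le f_\eps'\le1$ and $f_\eps(h)\ge h-\eps$. Two facts will be used repeatedly. If $H$ is slow, so is $f_\eps\circ H$, because its flow runs along the same orbits no faster. If $G$ is slow on $M$, then $G(x)-\pi|w|^2$ is slow on $M\times\C^l$, because every $w\ne0$ rotates with minimal period $1$.

\section{The energy-capacity inequality in tame manifolds}

In this section we deduce Theorem~\ref{main} from Theorem~\ref{squ}. Take a cylinder $M\times B^2(a)$, raise a bump on it over $U$, and make the matching dent over $\phi(U)$. We shall show that the resulting domain fits in a cylinder whose area exceeds $a$ by little more than the area of the shadow. The construction works in any symplectic manifold.

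First we thicken the hypersurface. Extend a disjunction $\Phi$ to $U\times\R$ by setting $\Phi(x,s)=(x,s,0)$ for $s\le0$ and $\Phi(x,s)=(\phi(x),s,0)$ for $s\ge1$.

\begin{lemma}\label{thick}
Let $U'$ be an open set with compact closure in $U$. For small $\delta>0$, the map $\Phi|_{U'\times\R}$ extends to a symplectic embedding
$$
\Psi:\big(U'\times\R\times(-\delta,\delta),\ \om+ds\wedge dv\big)\to M\times\R^2
$$
which equals $(x,s,v)$ for $s\le0$ and $(\phi(x),s,v)$ for $s\ge1$.
\end{lemma}

\begin{proof}
Choose a vector field $Y$ along $\Phi$ whose symplectic pairing with $\partial_s\Phi$ is that of $\partial_z$ with $\partial_t$, and whose pairing with $d\Phi(TU)$ is zero. These conditions are affine and can be solved at each point. The field $\partial_z$ satisfies them on the flat ends, so we may take $Y=\partial_z$ there. Since $\partial_s\Phi$ is characteristic, $Y$ is transverse to the hypersurface.

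Using a product metric, put $\Psi_0(x,s,v)=\exp_{\Phi(x,s)}(vY)$. For small $|v|$, and $x$ near the closure of $U'$, this is an embedding with the required form on the ends. The pulled-back symplectic form agrees with $\om+ds\wedge dv$ at the points of $\{v=0\}$ and over the ends. Integrating the difference in the $v$-direction gives a primitive which vanishes on these sets. Moser's argument therefore corrects $\Psi_0$ without changing it there.
\end{proof}

\begin{prop}\label{wrap}
Let $\Phi$ be a disjunction of $U$ whose shadow has area $e<\infty$. Let $F\ge0$ have compact support in $U$ and maximum $m>0$. Put $F_-=F$ and $F_+=F\circ\phi^{-1}$, both extended by zero, and let $G=F_--F_+$. For $a>m$, set
$$
Z=\{(x,w)\in M\times\C:\ \pi|w|^2\le a+G(x)\}.
$$
Then, for every $\eps>0$, there are an area form $\sigma$ on $S^2$ of total area $<a+e+2\eps$ and a symplectic embedding $\iota:Z\to(M\times S^2,\om\oplus\sigma)$ such that:

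{\rm(i)} the image misses a fiber $M\times\{y_0\}$;

{\rm(ii)} for some compact $K\subset M$, the part of $Z$ over $K$ goes into $K\times S^2$, and over $M-K$ the map $\iota$ is the product of the identity with a fixed embedding $B^2(a)\to S^2$;

{\rm(iii)} $\iota$ commutes up to homotopy with the projections to $M$.
\end{prop}

\begin{proof}
We deform the product form on $M\times S^2$ until it visibly contains $Z$, and then undo the deformation.

\smallskip\noindent
{\it The sphere.} Choose an open set $U'\supset\supp F$ with compact closure in $U$. The projection of $\Phi(\overline{U'}\times[0,1])$ to the plane is compact and has area $\le e$. It therefore has a bounded open neighborhood $O$ whose closure has area $<e+\eps$. Take $\Psi$ as in Lemma~\ref{thick}, with $\delta$ so small that
$$
\Psi\big(U'\times[0,1]\times(-\delta,\delta)\big)\subset M\times O .
$$
Choose a point $y_0$ of the plane lying neither in $\overline O$ nor in the strip $|z|\le\delta$. Let $D$ be a closed disc about the origin whose interior contains $\overline O$, $y_0$ and $[0,1]\times[-\delta,\delta]$.

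On $S^2=\R^2\cup\{\infty\}$ choose an area form $\sigma$ which equals $dt\wedge dz$ on $O$, gives $D$ area $<e+\eps$, and gives the disc $P=S^2-\Int D$ area $a+\eps$. Write $\Om=\om\oplus\sigma$. On $P$ take polar coordinates $(\rho,\theta)\in[0,a+\eps]\times\R/\Z$, centered at $\infty$, with $\sigma=d\rho\wedge d\theta$.

\smallskip\noindent
{\it The deformation.} Let $\beta$ have compact support in $(-\delta,\delta)$ and integral $1$. Push the $1$-form $F(x)\beta(v)\,dv$ forward by $\Psi$ and extend it by zero. Since $\Psi$ is proper on its support, this gives a smooth $1$-form $\Lambda_0$ on $M\times\R^2$. Over $\R^2-\Int D$ only the flat ends contribute, and
$$
\Lambda_0=F_-\,\eta_-+F_+\,\eta_+ .
$$
Here $\eta_\pm$ is the closed form which equals $\beta(z)\,dz$ where $\pm t>0$ and is zero elsewhere. The integrals of $\eta_-$ and $\eta_+$ over $\partial P=-\partial D$ are $1$ and $-1$ respectively. Hence there are functions $g_\pm$ on $P-\{\infty\}$ with
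$$
\eta_-=d\theta+dg_-,\qquad \eta_+=-d\theta+dg_+ .
$$
Because $a>m$, there is a function $k(\rho)$ which is $0$ near $\rho=0$, is $1$ for $\rho\ge a$, and satisfies $0\le k'<1/m$. Let $\chi(\rho)$ be $0$ for $\rho\le a$ and $1$ near $\rho=a+\eps$. Define $\Lambda=\Lambda_0$ on $M\times D$, and
$$
\Lambda=F_-\big(k\,d\theta+d(\chi g_-)\big)+F_+\big(-k\,d\theta+d(\chi g_+)\big)
\quad\mbox{on }M\times P .
$$
The two formulas match near $M\times\partial P$. Thus $\Lambda$ is a smooth $1$-form on $M\times S^2$ with compact support, and this support misses $M\times\{y_0\}$.

\smallskip\noindent
{\it Non-degeneracy.} We claim that $\Om_\tau=\Om+\tau\,d\Lambda$ is symplectic for $0\le\tau\le1$. On the product of an open subset of $M$ with a surface, let $E$ be a function on the first factor, and let $\sigma'$ and $\eta$ be a $2$-form and a $1$-form on the second. Counting degrees gives
$$
\big(\om+\sigma'+\tau\,d(E\eta)\big)^{n+1}=(n+1)\,\om^n\wedge(\sigma'+\tau E\,d\eta). \eqno(1)
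$$
At a point of $\supp\Lambda$ over $D$, use the coordinates $(x,s,v)$ given by $\Psi$. In them $\Om$ is locally a product form. Indeed, for $0\le s\le1$ the point lies over $O$, where $\sigma$ is standard, and for other $s$ the map $\Psi$ is a product. Here $\eta=\beta(v)\,dv$ is closed, so (1) is non-zero.

Over $P$, we use the fact that $F_-$ and $F_+$ have disjoint supports. Near any point at most one of the two terms of $\Lambda$ is present, so (1) applies. Its last factor is $(1+\tau k'G)\,\sigma$, which is positive since $G\ge-m$. This proves the claim.

\smallskip\noindent
{\it The embedding.} On $M\times\{\rho\le a\}$ we have
$$
\Om_1=\om+d\big((\rho+k(\rho)G(x))\,d\theta\big).
$$
The function $\rho+k(\rho)G(x)$ equals $\rho$ near $0$, has positive $\rho$-derivative, and takes the value $a+G(x)$ at $\rho=a$. Therefore
$$
(x,\rho,\theta)\mapsto\big(x,\ \rho+k(\rho)G(x),\ \theta\big)
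$$
is a symplectomorphism from $(M\times\{\rho\le a\},\Om_1)$ onto $Z$, where the target is written in the coordinates $\pi|w|^2$ and $\arg w/2\pi$.

The vector fields $Y_\tau$ defined by $\iota_{Y_\tau}\Om_\tau=-\Lambda$ generate an isotopy $\psi_\tau$, supported in $\supp\Lambda$, with $\psi_\tau^*\Om_\tau=\Om$. Let $\iota$ be the inverse of the map above, followed by $\psi_1^{-1}$. Properties (i)--(iii) follow, with $K$ the projection of $\supp\Lambda$ to $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Phi$ be a disjunction of $U=\Int A$ with shadow of area $e<\infty$. Let $F\ge0$ be slow, with compact support in $U$ and maximum $m>0$. We must show that $m\le e$.

A non-constant orbit of $G$ is either an orbit of $F$ or the image under $\phi$ of a reversed orbit of $F$. Since $\phi$ is homotopic to the inclusion, $G$ is slow. Also $\max G=m$. Choose $a>m$ and $\eps>0$, and consider the function
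$$
f_\eps\big(a+G(x)-\pi|w|^2\big).
$$
It is slow on $M\times\C$, it is supported in the interior of $Z$, and its maximum is at least $a+m-\eps$. Transport it to $M\times S^2$ by $\iota$ and extend it by zero. By (iii) the resulting function is slow, and by (i) and (ii) it satisfies the other hypotheses of Theorem~\ref{squ}. Hence
$$
a+m-\eps<a+e+2\eps .
$$
Now let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dyn}]
(i) We use the stabilization of \cite{Sch}. Let $v$ be the fiber coordinate of $T^*S^1$. A map which disjoins $A\times S^1$ also disjoins $A\times\{|v|\le\delta\}$ for some $\delta>0$. Let $F\ge0$ be slow and supported in $\Int A$, and let $0\le\chi\le1$ be supported in $(-\delta,\delta)$ with $\chi(0)=1$. Along an orbit of $F(x)\chi(v)$, both $F$ and $v$ are constant, and the angle turns at the constant speed $|F\chi'|$. On a contractible closed orbit this speed is zero, and what remains is an orbit of $\chi(v)F$. So $F\chi$ is slow. Apply Theorem~\ref{main} in the tame manifold $M\times T^*S^1$.

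(ii) The regular values in $(0,\max F)$ form an open set of full measure. On it $T$ is lower semi-continuous, by the Arzel\`a--Ascoli theorem. Hence $\int T$ is the supremum of $\int g$ over all smooth $g$ with compact support in this set and $0\le g\le T$. For such $g$, put $f(h)=\int_0^hg$. Then $f\circ F$ is slow, is supported in $\Int A$, and has maximum $\int g$. Apply Theorem~\ref{main}.
\end{proof}

\begin{remark}
Running along the characteristics to pass twice over one disc is the idea of \cite[\S2]{LM}. There the object to be embedded is a ball, and the sharp constant requires room in $M$ for a ball of twice the capacity. A slow function needs no such room, and the dent in $Z$ does not lower its maximum. The function $G$ generates the commutator familiar from \cite{EP,Sch}, and slow functions on regions under graphs were used in \cite{MSl}.
\end{remark}

\section{The Non-Squeezing Theorem}

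Throughout this section $M$ is tame, $V=M\times S^2$ and $\Om=\om\oplus\sigma$. Fix a split compatible structure $J_0=J_M\oplus j_0$. Its metric is complete, and all lengths and gradients below refer to this metric.

We quote the following from Lu \cite[Theorem 1.1 and \S4]{Lu}. On a tame manifold, the Gromov--Witten invariants are defined whenever at least one of the inserted cohomology classes has compact support. They do not depend on the compatible almost complex structure, as long as its metric remains uniformly equivalent to the given one. As in the closed case \cite{FO,P}, they are obtained from a virtual cycle which lies arbitrarily close to the space of stable maps, and which is the ordinary fundamental cycle when that space is regular. Tameness serves to confine the connected curves of bounded area through a compact set to a larger compact set.

\begin{prop}\label{curves}
Let $J$ be an $\Om$-compatible almost complex structure on $V$ which, outside a compact set, equals $J_M\oplus j$ for some complex structure $j$ on $S^2$. Then every point of $V$ lies on a stable $J$-holomorphic curve of genus $0$ in the class $[pt\times S^2]$.
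\end{prop}

\begin{proof}
The manifold $V$ is tame, and the metrics of $J$ and $J_0$ are uniformly equivalent. Consider the genus $0$ invariant in this class whose three insertions are dual to a point and to two fibers $M\times pt$. The first insertion has compact support.

A stable $J_0$-curve in this class projects to a curve of zero area in $M$, so it lies in some sphere $\{x\}\times S^2$. These spheres are regular, since their normal bundles are holomorphically trivial, and exactly one passes through each point. Thus the invariant equals $1$.

The union of the stable $J$-curves in this class is closed, by confinement and Gromov compactness. If it omitted a point, we could represent the first insertion by a form supported away from this union, and the invariant would be $0$.
\end{proof}

Now let $H$ and $K$ be as in Theorem~\ref{squ}. We may suppose that $\max H>0$. The critical values of $H$ form a compact set, because of the form of $H$ outside $K\times S^2$, and this set has measure zero by Sard's theorem. Given $0<\eps<1$, we can therefore choose a finite union $I\subset(0,\max H)$ of closed intervals of regular values with
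$$
|I|>\max H-\eps .
$$
Where $dH\ne0$, put
$$
X=X_H=J_0\nabla H,\qquad N=\frac{\nabla H}{|\nabla H|^2},\qquad \vartheta=\iota_N\Om,
$$
and let $\xi$ be the orthogonal complement of the $J_0$-complex line spanned by $N$ and $X$. Then $dH(N)=\vartheta(X)=1$ and $dH(X)=\vartheta(N)=0$, and both $dH$ and $\vartheta$ vanish on $\xi$.

The next lemma says that a short contractible loop cannot even approximately be an orbit. It is the only place where slowness is used.

\begin{lemma}\label{loops}
There is $\delta>0$ with the following property. Suppose that $0<T\le1-\eps$, and that $\gamma:\R/T\Z\to H^{-1}(I)$ is a smooth loop, contractible in $V$, with $\dot\gamma=X+\zeta$ and $\zeta\in\xi$. Then
$$
\int_0^T|\zeta|^2\,dt\ge\delta .
$$
\end{lemma}

\begin{proof}
Otherwise there are such loops $\gamma_i$, of periods $T_i$, with $\delta_i=\int|\zeta_i|^2\to0$.

Each $\gamma_i$ meets $K\times S^2$. Indeed, outside this set $X$ is tangent to the $S^2$ factor and $\xi=TM$. A loop lying there would project to a non-constant closed curve $y(t)$ in $S^2$ such that $(x,y(t))$ is an orbit of $X$ for every $x\notin K$. This orbit would be contractible and of period $<1$, contrary to hypothesis.

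Since $|X|$ is bounded, the length $\ell_i$ of $\gamma_i$ satisfies
$$
\ell_i\le CT_i+\sqrt{T_i\delta_i}. \eqno(2)
$$
By completeness all the loops lie in one compact set. Pass to a subsequence with $T_i\to T$.

Suppose that $T>0$. Rescaled to period $1$, the loops are bounded in $W^{1,2}$, so a subsequence converges uniformly. Passing to the limit in the integrated equation, we obtain a closed orbit of $X$ of period $T\le1-\eps$. It is contractible, being a uniform limit of contractible loops. It is non-constant, since $X\ne0$ on $H^{-1}(I)$. This contradicts slowness.

Suppose that $T=0$. By (2), a subsequence shrinks to a point of $H^{-1}(I)$. In a chart about this point, subtract from $\vartheta$ the form with constant coefficients which agrees with it at $\gamma_i(0)$. That form is exact, and the difference is $O(\ell_i)$ along $\gamma_i$. Hence
$$
T_i=\int_{\gamma_i}\vartheta\le C'\ell_i^2\le C''(T_i^2+T_i\delta_i).
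$$
Dividing by $T_i$ gives $1\le C''(T_i+\delta_i)\to0$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{squ}]
Put $\kappa=1/\delta$. Let $\chi:\R\to[0,1]$ equal $1$ on $I$ and have compact support in the set of regular values of $H$. Consider the positive function
$$
\nu=1-\chi(H)+\kappa\,\chi(H)\,|\nabla H|^2 .
$$
Define $J$ by
$$
J\nabla H=\nu X,\qquad JX=-\nabla H/\nu,\qquad J|_\xi=J_0|_\xi
$$
where $dH\ne0$, and by $J=J_0$ at the critical points. Since $\nu=1$ near the critical set, $J$ is smooth. It is $\Om$-compatible, and outside $K\times S^2$ it has the form $J_M\oplus j$. On $H^{-1}(I)$,
$$
JN=\kappa X,\qquad JX=-N/\kappa .
$$

By Proposition~\ref{curves}, there is a stable $J$-curve in the class $[pt\times S^2]$ through a point where $H$ is maximal. Let $u_1,\dots,u_q:\C P^1\to V$ be its components. Their areas add up to $\lambda$. The curve is connected and projects onto $S^2$, so it meets $M\times\{y_0\}$, and $H$ takes every value in $[0,\max H]$ on it.

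Let $u$ be one of the components, and let $h\in I$ be a regular value of $H\circ u$. Then $(H\circ u)^{-1}(h)$ is a finite union of circles. If $\tau\ne0$ is tangent to one of them, then $du(\tau)=bX+\zeta$ with $\zeta\in\xi$, and
$$
d(H\circ u)(i\tau)=dH\big(J\,du(\tau)\big)=-b/\kappa .
$$
Regularity forces $b\ne0$. We may therefore parametrize each circle so that $b=1$. Its image under $u$ is then a loop $\gamma$, of some period $T_\gamma$, with $\dot\gamma=X+\zeta$. This loop is contractible, because every circle in $\C P^1$ bounds a disc. By Lemma~\ref{loops}, either $T_\gamma>1-\eps$ or $\kappa\int|\zeta|^2\ge1$. In both cases
$$
\int_0^{T_\gamma}\big(1+\kappa|\zeta|^2\big)\,dt\ge1-\eps . \eqno(3)
$$

With $\tau$ normalized by $b=1$, we compute
$$
u^*\Om\,(\tau,i\tau)=\frac1\kappa+|\zeta|^2,\qquad
u^*(dH\wedge\vartheta)(\tau,i\tau)=\frac1\kappa .
$$
Thus, along these circles,
$$
u^*\Om=\big(1+\kappa|\zeta|^2\big)\,d(H\circ u)\wedge u^*\vartheta ,
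$$
and $u^*\vartheta$ restricts to $dt$ on each of them. Everywhere else $u^*\Om\ge0$.

Almost every $h\in I$ is a regular value of all the functions $H\circ u_1,\dots,H\circ u_q$, and at least one loop $\gamma$ lies on each such level. Fubini's theorem and (3) give
$$
\lambda\ \ge\ \int_I\ \sum_{\gamma\subset H^{-1}(h)}\int_0^{T_\gamma}\big(1+\kappa|\zeta|^2\big)\,dt\,dh
\ \ge\ (1-\eps)(\max H-\eps).
$$
Since $\eps$ was arbitrary, $\max H\le\lambda$.

For the last assertion, identify $\Int B^2(\lambda)$ with $S^2-\{y_0\}$. A loop in $M\times\Int B^2(\lambda)$ is contractible there if and only if it is contractible in $V$. So a slow function with compact support extends by zero to a slow function on $V$.
\end{proof}

\section{Embedding compact sets in closed manifolds}

It remains to prove Theorem~\ref{any}. Multiplying by a ball does not change the shadow of a disjunction. We may therefore reduce to the closed case of Theorem~\ref{main} by means of the following lemma. Its proof combines the embedding method of Tischler \cite{T} with Thurston's construction of symplectic forms on fiber bundles.

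\begin{lemma}\label{embed}
Every compact subset $K$ of a symplectic manifold has an open neighborhood $M'$ such that, for some $l$ and some $r>0$, the product $M'\times B^{2l}(r)$ embeds symplectically in a closed symplectic manifold of the same dimension.
\end{lemma}

\begin{proof}
Let $M_1\supset K$ be the interior of a compact submanifold of codimension $0$ with boundary. Regard $TM_1$ as a complex bundle, and write it as $g_0^*\mathcal T$, where $g_0$ maps $M_1$ to a complex Grassmannian $\rm Gr$ with tautological bundle $\mathcal T$. Give $\rm Gr$ a K\"ahler form $\om_{\rm Gr}$.

The class $[\om]-g_0^*[\om_{\rm Gr}]$ is a finite linear combination of integral classes with positive real coefficients. Each integral class is pulled back from the positive generator of $H^2(\C P^N)$, for $N$ large. Hence there is a product $(W_1,\om_1)$ of $\rm Gr$ with suitably scaled projective spaces, and a map $g:M_1\to W_1$ with first component $g_0$, such that
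$$
\om-g^*\om_1=d\alpha
$$
for some $1$-form $\alpha$.

Choose an embedding $y=(y_1,\dots,y_p):M_1\to\R^p$. The forms $dy_i$ span the cotangent bundle, so $\alpha=\sum x_i\,dy_i$ for some smooth functions $x_i$. Then $(g,x,y)$ is a symplectic embedding of $M_1$ in $W_1\times\R^{2p}$. Restrict it to a neighborhood $M_2$ of $K$ which is relatively compact in $M_1$. We may then replace $\R^{2p}$ by a large torus, and obtain a symplectic embedding of $M_2$ in the closed manifold $W=W_1\times T^{2p}$. Its symplectic normal bundle $\mathcal N$ satisfies
$$
\mathcal N\oplus\mathcal T|_{M_2}\cong TW|_{M_2}
$$
as complex bundles. Choose a complex bundle $\mathcal C$ over $W$ with $TW\oplus\mathcal C$ trivial, and put $\mathcal E=\mathcal T\oplus\mathcal C$. Then $\mathcal N\oplus\mathcal E|_{M_2}$ is trivial.

Let $\pi:\widehat W\to W$ be the bundle of complex lines in $\mathcal E\oplus\C$, and identify $W$ with the section $0\oplus\C$. A unitary connection on $\mathcal E$ induces one on the hyperplane bundle of $\widehat W$. Its Chern form $\varpi$ is closed and is the Fubini--Study form on each fiber. It vanishes on $W$, and makes $TW$ orthogonal to the fibers. For small $\eps>0$ the form $\pi^*\om_W+\eps\varpi$ is symplectic, and $W$ is a symplectic submanifold with its original form and with normal bundle $\mathcal E$.

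Thus $M_2$ is a symplectic submanifold of $\widehat W$ with trivial normal bundle. The symplectic neighborhood theorem now gives the result, for any neighborhood $M'$ of $K$ which is relatively compact in $M_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{any}]
Take $r(K)=r$ from Lemma~\ref{embed}. Let $\Phi$ be a disjunction of $U$ with image in $K\times\R^2$ and with shadow of area $e$. The product of $\Phi$ with the identity of $\Int B^{2l}(r)$ is a disjunction of $U\times\Int B^{2l}(r)$ in the closed manifold $\widehat W$, and it has the same shadow. By Theorem~\ref{main},
$$
e\ge\chz\big(U\times\Int B^{2l}(r)\big).
$$
Let $0<m<\min\{\chz(U),r\}$. There is a function $F\ge0$ with compact support in $U$, with maximum $m$, and with no non-constant closed orbits of period $<1$. Then
$$
f_\eps\big(F(x)-\pi|w|^2\big)
$$
has compact support in $U\times\Int B^{2l}(r)$, has no such orbits either, and has maximum at least $m-\eps$. Hence $e\ge m-\eps$ for all such $m$ and all $\eps>0$.
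\end{proof}

\end{document}
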